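\documentclass[12pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bT}{\mathsf{T}}
\newcommand{\bv}{\mathsf{v}}
\newcommand{\bw}{\mathsf{w}}
\newcommand{\bz}{\mathsf{z}}
\newcommand{\be}{\mathsf{e}}
\newcommand{\ba}{\mathsf{a}}
\newcommand{\bb}{\mathsf{b}}
\newcommand{\bB}{\mathsf{B}}
\newcommand{\bJ}{\mathsf{J}}
\newcommand{\bM}{\mathsf{M}}
\newcommand{\bV}{\mathsf{V}}
\newcommand{\fb}{\mathbf{f}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cR}{\mathscr{R}}
\newcommand{\cT}{\mathscr{T}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Be}{\mathfrak{Be}}
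\newcommand{\QM}{\mathsf{QM}}
\newcommand{\Rel}{\mathsf{Rel}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pt}{pt}
\DeclareMathOperator{\tp}{top}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Definition}{Definition}

\begin{document}

\title{Relations between descendents in quasimap counts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the relative insertion equivalent to an arbitrary descendent insertion in K-theoretic quasimap counts, and we find all linear relations between descendents. The relations come from Hecke modifications of quasimaps.

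The results hold in nonlocalized K-theory, with explicit denominators in the K\"ahler variables. They apply to all Nakajima varieties, and also to hypertoric varieties, symmetric quiver varieties, and Laumon spaces.
\end{abstract}

\section{Introduction}

\subsection{Overview}

\subsubsection{}

Let $X$ be a Nakajima variety, presented as the stable locus in a stack $\fX=[\mu^{-1}(0)/G]$, and let a torus $\bT$ act on both. A count of quasimaps $C\dashrightarrow X$ admits two kinds of conditions at a point $p\in C$. One may evaluate in the stack and insert a class from
$$
\cD=K_\bT(\fX)\,,
$$
the Grothendieck group of coherent sheaves. We call these classes \emph{descendents}. They include the tautological classes, as well as the insertions with denominators introduced by Aganagic and Okounkov \cite{AO}. Alternatively, one may let the curve bubble at $p$ and insert a \emph{relative} class from $K_\bT(X)$.

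By degeneration of $C$, every descendent is equivalent to a unique relative insertion. This defines a map
\begin{equation}\label{Rel}
\Rel:\cD\to K_\bT(X)[q^{\pm1}][[z]]\,,
\end{equation}
where $q$ is the weight of $T_pC$ and $z$ records the degree. The problem considered in this paper is to compute this map and its kernel.

\subsubsection{}

The main theorem of \cite{AO} computes \eqref{Rel} on one copy of $K_\bT(X)$ inside $\cD$. This copy is cut out by bounds on weights, and we call it the \emph{window} of small ample slope. On it, $\Rel$ is the restriction to $X$. Dinkins \cite{D} treated windows of all slopes, in terms of the wall-crossing operators of Okounkov and Smirnov \cite{OS}. The capped vertex with tautological descendents, and with it $\Rel$, is rational in $z$. This was proved by Smirnov \cite{S} for instanton moduli spaces and by Zhu \cite{Zhu} for all Nakajima varieties.

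The kernel of $\Rel$ consists of the relations in the quantum difference module of $X$, and at $q=1$ in its quantum K-theory. To our knowledge, generators of this kernel were not known for a general quiver. See the introduction to \cite{DKK} for the role of the analogous kernel in cohomology.

\subsubsection{}

The case $X=T^*\bP^{n-1}$ shows what to expect. Tautological descendents are Laurent polynomials in one variable $x$, and a shift of the summation index in the vertex function gives the equivalences
$$
x^k\prod_{j=1}^n(x-a_j)\ \sim\ zq^k\,x^k\prod_{j=1}^n(a_j-\hbar x)\,,\qquad k\in\Z\,.
$$
They reduce any Laurent polynomial to the window spanned by $x,\dots,x^n$. Each step removes an extreme term, and divides by $1-(-\hbar)^nzq^k$ or by $1-zq^k$.

\subsubsection{}

For $X=\cM(\bv,\bw)$ and a dimension vector $0<\beta\le\bv$, let $\lambda$ be the cocharacter of $G$ that scales a summand of dimension $\beta$. A class $g$ on the fixed stack of $\lambda$ has two Hall inductions to $\fX$, in which this summand becomes a quotient or a subrepresentation. We show that
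\begin{equation}\label{cyc}
\Ind_\lambda g\ \sim\ z^\beta q^k\,\Ind_{-\lambda}(\kappa_\lambda^{-1}g)\,,
\end{equation}
where $\kappa_\lambda$ is an explicit character and $k$ is the shifted $\lambda$-weight of $g$.

Our main result is Theorem \ref{t1} in Section \ref{s_main}. It says that \emph{the relations \eqref{cyc} generate all relations between descendents}. It also expresses $\Rel(F)$, for every $F\in\cD$, as a finite ordered product of explicit operators applied to $F$. In the K\"ahler variables $\bz$ of \cite{AO}, the only elements inverted in these statements are
\begin{equation}\label{poles}
1-(-\hbar^{1/2})^{r_\beta}\,\bz^{\pm\beta}q^k\,,\qquad r_\beta=\beta\cdot\bw-(\beta,\bv-\beta)\,,
\end{equation}
where $(\,\cdot\,,\cdot\,)$ is the Cartan form. No assumption is made on the torus $\bT$ or on its fixed points. The theorem of \cite{AO} is the case in which the product is empty. We deduce it from \eqref{cyc}.

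\subsubsection{}

Theorem \ref{t2} shows that $\Rel$ needs the denominator \eqref{poles} only if $\beta$ is proportional to a root and $\cM(\bv-\beta,\bw)$ is nonempty. For Hilbert schemes of points in $\C^2$ our denominators are optimal, multiplicities included, see Section \ref{s_Hilb}. We do not determine the exact polar divisor for a general quiver.

Since the denominators are explicit, the parameters may be specialized. Proposition \ref{pBethe} shows, for any quiver and any $z$ off the divisors \eqref{poles} with $q=1$, that the admissible solutions of the Bethe equations are isolated and give linearly independent Bethe vectors.

\subsubsection{}

The proofs use neither a quantum group nor a symplectic form. We therefore work with a class of GIT quotients that also contains smooth hypertoric varieties, moduli of representations of symmetric framed quivers, and the finite and affine Laumon spaces. Orbifold quotients and general critical loci are not covered.

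\subsection{Targets and insertions}

\subsubsection{}

Let $G$ be a connected reductive group with maximal torus $H$, Weyl group $W$, and Lie algebra $\fg$. Let $\mu:M\to E$ be an equivariant polynomial map of $G\times\bT$-modules, and let $Z$ be its derived zero locus. We set $\fX=[Z/G]$ and denote by $X\subset\fX$ the semistable locus for a character $\theta$ of $G$. Two virtual modules will be used throughout:
$$
\cT=M-E-\fg\,,\qquad U=M+E^\vee-\fg\,.
$$

For a virtual module $V$ and a cocharacter $\sigma$ of $H$, we write $V^\sigma$, $V_{\sigma>0}$, $V_{\sigma\le0}$, and so on for the parts of $V$ of zero, positive, or nonpositive weight. The subgroups $G^\sigma\subset G_{\sigma\le0}$ have Lie algebras $\fg^\sigma\subset\fg_{\sigma\le0}$. Sums and products over $\chi\in V$ run over the weights of $H\times\bT$, with multiplicities. We set
$$
\be(V)=\prod_{\chi\in V}(1-\chi^{-1})\,.
$$

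A $W$-invariant norm on cocharacters decomposes the unstable locus of $M$ into finitely many Kempf--Ness strata
\begin{equation}\label{KN}
S_\sigma=G\times_{G_{\sigma\le0}}\left(M^\sigma_\circ\times M_{\sigma<0}\right),\qquad\la\theta,\sigma\ra>0\,,
\end{equation}
where $M^\sigma_\circ\subset M^\sigma$ is open, see e.g.\ \cite{HL}. They can be added to the semistable locus one at a time, keeping the union open.

\subsubsection{}\label{s_ass}

We make three assumptions. For the targets listed above they are checked in the Appendix.

\begin{itemize}
\item[(A1)] \emph{Symmetry.} As a $G$-module, $\cT$ is self-dual, and hence so is $U$. A virtual $G\times\bT$-module $P$ is fixed such that, for all $\sigma$,
\begin{equation}\label{level}
2\sum_{\chi\in P}\la\chi,\sigma\ra^2=\sum_{\chi\in\cT}\la\chi,\sigma\ra^2\,.
\end{equation}
For a Nakajima variety we take $P$ to be a polarization.

\item[(A2)] \emph{Unimodularity.} A finite $W$-invariant spanning set $\Xi$ of characters of $H$ is fixed, which contains the nonzero weights of $M$, $E$, and $\fg$. The hyperplanes $\chi^\perp$, $\chi\in\Xi$, cut out a fan. The primitive generators of its one-dimensional cones will be called \emph{rays}. Every ray $\lambda$ satisfies
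$$
\la\theta,\lambda\ra\ne0\,,\qquad\la\chi,\lambda\ra\in\{0,\pm1\}\quad\text{for all }\chi\in\Xi\,.
$$

\item[(A3)] \emph{Transversality.} Along the semistable part of $Z$, the action of $G$ is free and $d\mu$ is onto. For each stratum \eqref{KN}, the map $d\mu:M_{\sigma<0}\to E_{\sigma<0}$ is onto at all points of $Z\cap M^\sigma_\circ$.
\end{itemize}

\subsubsection{}

The space $\QM$ of quasimaps from $C$ is the open part of the derived stack of maps $f:C\to\fX$ on which $f$ generically lands in $X$. Its structure sheaf is the virtual structure sheaf for the obstruction theory of \cite{CKM,O}. The evaluation map $\ev_p:\QM\to\fX$ has tangent complex $R\Gamma(C,f^*T_\fX(-p))$. This complex has no $H^2$, because $\mathscr{H}^1(f^*T_\fX)$ is a torsion sheaf. Thus $\ev_p$ is quasi-smooth, and $\ev_p^*F$ is defined for every $F\in\cD$.

A tautological descendent is a class $F=\bp\cdot\cO_\fX$ with $\bp\in K_{G\times\bT}(\pt)$. When $\be(E)\ne0$, any $F$ has an associated rational function
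$$
\fb(F)=\frac{\text{class of $F$ in $K_{G\times\bT}(M)$}}{\be(E)}\,,
$$
and $\fb(\bp\cdot\cO_\fX)=\bp$. For Nakajima varieties, $\be(E)$ is the denominator $\Delta_\hbar$ of \cite{AO}.

Quasimaps of degree $d$ are counted with the weight
$$
z^d\,\Theta\,,\qquad\Theta=\det R\Gamma(C,f^*P)^{-1}\,.
$$
For Nakajima varieties, this agrees with the symmetrized counts of \cite{AO,O} up to a constant, an insertion away from $p$, and the substitution
\begin{equation}\label{zz}
z^d=\bz^d\,\hbar^{-\la\det P,d\ra/2}\,.
\end{equation}

\subsubsection{}\label{s_facts}

Take $C=\bP^1$ and $p=0$, and require the quasimap to be nonsingular at $\infty$. Pushforward along $\ev_\infty$ is then defined by localization in $q$. We multiply it by $\det P$, and denote the result by $\bV(F)$ for a descendent $F$ at $0$ and by $\bJ(\alpha)$ for a relative insertion $\alpha$. The constant terms are $F|_X$ and $\alpha$. The other coefficients lie in $K_\bT(X)[q^{\pm1}]$ with the elements $1-tq^n$ inverted, where $n\ne0$ and $t$ is a character of $\bT$.

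We quote three facts about quasimaps.

\begin{itemize}
\item[(Q1)] Nonconstant quasimaps have $\la\theta,d\ra>0$, and only finitely many degrees $d$ lie below any bound on $\la\theta,d\ra$, see \cite{CKM}. The symbol $[[z]]$ refers to series with this finiteness property.

\item[(Q2)] There is a $K_\bT(\pt)$-linear map \eqref{Rel}, with constant term $F\mapsto F|_X$, such that the descendent $F$ at $p$ may be replaced by the relative insertion $\Rel(F)$, whatever the insertions away from $p$. In particular, $\bV=\bJ\circ\Rel$. This is the degeneration formula of \cite[Section 6.5]{O}, and $\Rel$ is the capped vertex followed by the inverse of the glue operator.

\item[(Q3)] For $d\ne0$, the coefficient of $z^d$ in $\bJ$ is $O(q)$ as $q\to0$ and $O(1)$ as $q\to\infty$, see \cite[Section 7.1]{O}.
\end{itemize}

The reference \cite{O} is written for Nakajima varieties, but its proofs of these facts do not depend on the target. For (Q2), quasimaps from degenerating curves are quasi-smooth over the product of $\fX$ with the stack of domains, and one pulls back an identity from the second factor. For (Q3), a fixed quasimap is constant on the parametrized component, so $q$ enters only through the factor $(1-q^{-1}\psi)^{-1}$ for smoothing the node. Twists like $\Theta$ on general GIT quotients are studied in \cite{RZ}.

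\subsection{Sources of the argument}

\subsubsection{}

The relations \eqref{cyc} are a geometric form of the total differences in the theory of $q$-hypergeometric integrals, see \cite{TV}. For the Jordan quiver, with $q=1$ and generic parameters, Feigin, Jimbo, Miwa, and Mukhin \cite{FJMM} showed that twisted commutators in a shuffle bimodule are complementary to a subspace given by degree bounds, and they derived the Bethe equations from this. Our presentation and Proposition \ref{pBethe} are modeled on their work.

For hypertoric varieties, the quantum difference module is described by Smirnov and Zhou \cite{SZ} and by Zhou \cite{Zhou}. The latter paper also studies change of stability, and approaches nonabelian groups through abelianization. Hecke modifications of quasimaps are used by Botta and Tamagni \cite{BT} to construct Hall algebra actions in critical cohomology.

\subsubsection{}

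Removing extreme weights by means of induced classes is the method of \v{S}penko and Van den Bergh \cite{SVdB} and of Halpern-Leistner and Sam \cite{HLS}. For shuffle algebras, the corresponding calculus of leading terms is due to Negu\c{t} \cite{N}. Lemma \ref{l3} is a K-theoretic form of an argument in \cite{HL}. The last step in the proof of Theorem \ref{t1} is the rigidity argument of \cite{AO,O}.

\section{Main result}

\subsection{Relations from Hecke modifications}

\subsubsection{}

For a cocharacter $\sigma$, let $Z^\sigma$ and $Z_{\sigma\le0}$ be the derived zero loci of $\mu:M^\sigma\to E^\sigma$ and $\mu:M_{\sigma\le0}\to E_{\sigma\le0}$. In the diagram
$$
\fX^\sigma=[Z^\sigma/G^\sigma]\ \xleftarrow{\ \gr\ }\ \fX_\sigma=[Z_{\sigma\le0}/G_{\sigma\le0}]\ \xrightarrow{\ \pi\ }\ \fX
$$
the map $\gr$ is quasi-smooth and $\pi$ is proper. We set
$$
\cD^\sigma=K_\bT(\fX^\sigma)\,,\qquad\Ind_\sigma=\pi_*\gr^*:\cD^\sigma\to\cD\,.
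$$
The group $\cD^\sigma=\cD^{-\sigma}$ is graded by the weights of $\sigma$. On rational functions, induction is the shuffle formula
\begin{equation}\label{shuffle}
\fb(\Ind_\sigma g)=\sum_{w\in W/W^\sigma}w\big(\fb(g)\,\be(\cT_{\sigma>0})\big)\,.
\end{equation}
By the Hilbert--Mumford criterion,
\begin{equation}\label{unst}
(\Ind_\sigma g)\big|_X=0\qquad\text{if}\quad\la\theta,\sigma\ra>0\,.
\end{equation}

\subsubsection{}

To a ray $\lambda$ we attach the integers
$$
r_\lambda=\rk\cT_{\lambda>0}\,,\qquad
\ell_\lambda=\sum_{\chi\in P}\binom{\la\chi,\lambda\ra+1}{2}=\frac{r_\lambda+\la\det P,\lambda\ra}{2}
$$
and the monomials
$$
\kappa_\lambda=\prod_{\chi\in P}\chi^{\la\chi,\lambda\ra}\,,\qquad
c_\lambda=\frac{(-1)^{r_\lambda}}{\kappa_\lambda\,\det\cT_{\lambda<0}}\,.
$$
Here $\kappa_\lambda$ is a character of $G^\lambda\times\bT$. The bilinear form of \eqref{level} gives
$$
\la\kappa_\lambda,\sigma\ra=\tfrac12\la\det\cT_{\lambda>0},\sigma\ra-\tfrac12\la\det\cT_{\lambda<0},\sigma\ra=-\la\det\cT_{\lambda<0},\sigma\ra\,,
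$$
so $c_\lambda$ is a character of $\bT$, up to sign. A cocharacter pairs with the characters of $G$, and so it defines a monomial $z^\lambda$.

\begin{Definition}
For a ray $\lambda$ and a class $g\in\cD^\lambda$ of $\lambda$-weight $k+\ell_\lambda$, we set
\begin{equation}\label{partial}
\partial_\lambda g=\Ind_\lambda g-z^\lambda q^k\,\Ind_{-\lambda}(\kappa_\lambda^{-1}g)\,.
\end{equation}
\end{Definition}

All maps are extended linearly in $z$ and $q$.

\begin{Proposition}\label{p1}
We have $\Rel(\partial_\lambda g)=0$.
\end{Proposition}

\begin{proof}
Since $\bJ$ is invertible, it suffices to show that $\bV(\partial_\lambda g)=0$.

Let $\mathscr{H}$ be the stack of pairs of $G$-bundles $\mathscr{G}_\pm$ on $C$, identified away from $p$, in relative position $\lambda$. This means that, after a local reduction of $\mathscr{G}_-$ to $H$, the bundles associated to any module $V$ satisfy
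\begin{equation}\label{Hecke}
\mathscr{V}_+=\bigoplus_{\chi}\mathscr{V}_{-,\chi}\big(\la\chi,\lambda\ra\,p\big)\,.
\end{equation}
By (A2), $\lambda$ is minuscule. So, for either sign, a point of $\mathscr{H}$ is the same as a bundle $\mathscr{G}_\pm$ with a reduction of its fiber at $p$ to $G_{\pm\lambda\le0}$.

For $V=M$ or $E$, put $\mathscr{V}_\cap=\mathscr{V}_+\cap\mathscr{V}_-$. The $\lambda$-weights of $V$ are $0$ and $\pm1$, so we have exact sequences
$$
0\to\mathscr{V}_\cap\to\mathscr{V}_\pm\to\big(V/V_{\pm\lambda\le0}\big)_p\to0\,.
$$
They identify $R\Gamma(\mathscr{V}_\cap)$ with the derived fiber product $R\Gamma(\mathscr{V}_\pm)\times_VV_{\pm\lambda\le0}$. The map $\mu$ takes $\mathscr{M}_\cap$ to $\mathscr{E}_\cap$, compatibly with these identifications. Let $\mathsf{Hk}$ be the generically stable part of the derived zero locus of
$$
\mu:R\Gamma(\mathscr{M}_\cap)\to R\Gamma(\mathscr{E}_\cap)
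$$
over $\mathscr{H}$. Zero loci commute with fiber products, and therefore
\begin{equation}\label{twoways}
\QM\times_\fX\fX_\lambda\ \cong\ \mathsf{Hk}\ \cong\ \QM\times_\fX\fX_{-\lambda}\,.
\end{equation}
By base change, both terms of $\bV(\partial_\lambda g)$ are pushforwards from $\mathsf{Hk}$. The two quasimaps in \eqref{twoways} agree away from $p$, and it remains to compare the integrands.

First, $\deg\mathscr{G}_+=\deg\mathscr{G}_-+\lambda$. Second, both maps $\gr_\pm:\mathsf{Hk}\to\fX^\lambda$ take the value of the section in
$$
\mathscr{M}_\cap\big/\big(\mathscr{M}_+(-p)+\mathscr{M}_-(-p)\big)=M^\lambda\,,
$$
and likewise for $E$. By \eqref{Hecke}, the two $G^\lambda$-torsors differ by the central twist $\lambda(T_pC)$. Hence $\gr_+^*g=q^{k+\ell_\lambda}\gr_-^*g$.

Third, the ratio $\Theta_+/\Theta_-$ is local at $p$. It is given by a character of the automorphism group of the local modification, and so may be computed for split bundles. By \eqref{Hecke}, a weight $\chi$ with $\la\chi,\lambda\ra=n$ multiplies $\det R\Gamma$ by $\chi^nq^{n(n+1)/2}$. Hence
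$$
\Theta_+=q^{-\ell_\lambda}\,\gr_-^*(\kappa_\lambda^{-1})\,\Theta_-\,.
$$
The three comparisons together give the factor $z^\lambda q^k\kappa_\lambda^{-1}$ in \eqref{partial}.
\end{proof}

\subsection{Degrees and leading terms}

\subsubsection{}

By d\'evissage, $\cD$ is the Grothendieck group of equivariant complexes of vector bundles on $M$ that are exact off $Z$. Restricting such complexes to $M^\sigma$ defines
$$
\Res_\sigma:\cD\to\cD^\sigma\,.
$$
Let $\tp_\sigma F$ be the largest $\sigma$-weight in $\Res_\sigma F$, or $-\infty$ if $\Res_\sigma F=0$. The same notation applies to classes on fixed stacks. We define
\begin{align*}
\deg_\sigma F&=\tp_\sigma F-h(\sigma)\,,\\
h(\sigma)&=\tfrac14\sum_{\chi\in U}|\la\chi,\sigma\ra|+\tfrac12\la\det P,\sigma\ra-\tfrac12\la\det E,\sigma\ra\,.
\end{align*}
For a ray we have $h(\lambda)=\ell_\lambda+\rk E_{\lambda<0}$, so the degrees at rays are integers.

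The degree is $W$-invariant and positively homogeneous in $\sigma$. Suppose $\sigma$ and $\sigma'$ lie in a common closed cone of the fan. Then $\Res_{\sigma+\sigma'}$ factors through both $\Res_\sigma$ and $\Res_{\sigma'}$, and $h$ is linear on the cone. Therefore
\begin{equation}\label{subadd}
\deg_{\sigma+\sigma'}F\le\deg_\sigma F+\deg_{\sigma'}F\,.
\end{equation}

\subsubsection{}

By a \emph{bound} we mean a $W$-invariant convex function $\varphi$ of $\sigma$ that is linear on the cones of the fan. We write $\deg F\le\varphi$ if $\deg_\sigma F\le\varphi(\sigma)$ for all $\sigma$. By \eqref{subadd}, it is enough to check this at rays.

A bound is \emph{strictly convex} if $\varphi(\sigma+\sigma')<\varphi(\sigma)+\varphi(\sigma')$ whenever $\sigma$ and $\sigma'$ lie in no common cone. An example is
$$
\|\sigma\|=\sum_{\chi\in\Xi}|\la\chi,\sigma\ra|\,,
$$
and the degree of every $F$ is at most some multiple of it.

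A \emph{slope} is a linear bound, that is, a real character $s$ of $G$. Its \emph{window} is
$$
\cD[s]=\{F\in\cD:\ \deg F\le s\}\,.
$$
For Nakajima varieties these are the inequalities of \cite[Proposition 2]{AO}, imposed here in K-theory with supports. The hyperplanes $\la s,\lambda\ra=k$, for rays $\lambda$ and integers $k$, are called \emph{walls}. A slope is \emph{generic} if it lies on no wall.

\subsubsection{}

We need a Mackey formula. Put
$$
\cN_\nu=(M-\fg)_{\nu>0}+E_{\nu<0}\,.
$$
For $g\in\cD^\lambda$ and $\nu=w\lambda$, let $g_\nu=wg\in\cD^\nu$.

\begin{Lemma}\label{l1}
For all cocharacters $\lambda$ and $\sigma$,
\begin{equation}\label{Mackey}
\Res_\sigma\Ind_\lambda g=\sum_{\nu\in W^\sigma\backslash W\lambda}\Ind_\nu\Big(\Res_\sigma g_\nu\cdot\be\big((\cN_\nu)_{\sigma\ne0}\big)\Big)\,.
\end{equation}
On the right, $\Ind_\nu$ is the induction for the stack $\fX^\sigma$, which preserves $\sigma$-weights. Denominators are expanded in series with $\sigma$-weights bounded above.
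\end{Lemma}

\begin{proof}
Restriction of equivariance from $G^\sigma$ to $H$ is injective, so we may work $H\times\bT$-equivariantly. View $\gr^*g$ as a class with supports on the smooth variety $Y=G\times_{G_{\lambda\le0}}M_{\lambda\le0}$, which is proper over $M$. The components of $Y^\sigma$ are
$$
Y_\nu=G^\sigma\times_{(G^\sigma)_{\nu\le0}}(M^\sigma)_{\nu\le0}\,,
$$
with normal bundles $N_\nu=(\fg_{\nu>0}+M_{\nu\le0})_{\sigma\ne0}$.

The localization theorem for coherent sheaves \cite{Th} says that pushforward from the $\sigma$-fixed locus becomes an isomorphism once the elements $1-\chi$ with $\la\chi,\sigma\ra\ne0$ are inverted. Together with the self-intersection formula, it expresses the left side of \eqref{Mackey} as the sum of the pushforwards of
$$
(\gr^*g)\big|_{Y_\nu}\cdot\frac{\be(M_{\sigma\ne0})}{\be(N_\nu)}\,.
$$
The class $\gr^*g$ is obtained from the flat pullback of $g$ by imposing the components of $\mu$ in $E_{\lambda<0}$. On $Y_\nu$, the components of $\mu$ of nonzero $\sigma$-weight vanish identically. So
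$$
(\gr^*g)\big|_{Y_\nu}=\gr^*(\Res_\sigma g_\nu)\cdot\be\big((E_{\nu<0})_{\sigma\ne0}\big)\,,
$$
and \eqref{Mackey} follows.
\end{proof}

\subsubsection{}

Let $\lambda$ be a ray and $k$ an integer. Given $F\in\cD$, let $u$ be the component of $\lambda$-weight $k+h(\lambda)$ in $\Res_\lambda F$, and put
$$
g=(-1)^{\rk E_{\lambda<0}}\det E_{\lambda<0}\cdot u\,.
$$
This class has weight $k+\ell_\lambda$.

\begin{Definition}\label{d2}
We define linear operators on $\cD$ by
$$
\ba_{\lambda,k}F=F-\Ind_\lambda g\,,\qquad
\bb_{\lambda,k}F=F-c_\lambda^{-1}\Ind_{-\lambda}(\kappa_\lambda^{-1}g)\,,
$$
and we set
\begin{equation}\label{B}
\bB_{\lambda,k}=\frac{\ba_{\lambda,k}-y_{\lambda,k}\,\bb_{\lambda,k}}{1-y_{\lambda,k}}\,,\qquad y_{\lambda,k}=c_\lambda z^\lambda q^k\,.
\end{equation}
\end{Definition}

Comparing with \eqref{partial}, we see that
\begin{equation}\label{Bpartial}
\bB_{\lambda,k}F=F-\frac{\partial_\lambda g}{1-y_{\lambda,k}}\,.
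\end{equation}

\begin{Lemma}\label{l2}
Let $\varphi$ be a strictly convex bound with $\varphi(\lambda)=k$, and let $\deg F\le\varphi$. Then both $\ba_{\lambda,k}F$ and $\bb_{\lambda,k}F$ have degree at most $\varphi$. The inequality is strict at $\lambda$, and at every ray where it was strict for $F$.
\end{Lemma}

\begin{proof}
The definitions of $g$ and $c_\lambda$ give
\begin{equation}\label{kernels}
g\,\be(\cN_\lambda)=u\,\be(U_{\lambda>0})\,,\qquad
c_\lambda^{-1}\kappa_\lambda^{-1}g\,\be(\cN_{-\lambda})=u\,\be\big((U_{\lambda<0})^\vee\big)\,.
\end{equation}
The modules $U_{\lambda>0}$ and $(U_{\lambda<0})^\vee$ have the same $H$-weights.

Fix a ray $\sigma$ and apply \eqref{Mackey} to either of the two classes subtracted from $F$. In both cases the terms are indexed by $\nu\in W\lambda$. By \eqref{kernels}, the $\sigma$-weights in the term $\nu$ are at most
\begin{equation}\label{termwt}
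\tp_\sigma u_\nu+\sum_{\chi\in U_{\nu>0}}\max\big(0,-\la\chi,\sigma\ra\big)\,.
\end{equation}
For $N\gg0$, the class $\Res_\sigma u_\nu$ is the component of $\nu$-weight $k+h(\nu)$ in $\Res_{N\nu+\sigma}F$. Hence
\begin{equation}\label{topu}
\tp_\sigma u_\nu\le\deg_{N\nu+\sigma}F-Nk+h(N\nu+\sigma)-Nh(\nu)\,.
\end{equation}
From the self-duality of $U$ we get
\begin{equation}\label{hid}
h(N\nu+\sigma)-Nh(\nu)=h(\sigma)-\sum_{\chi\in U_{\nu>0}}\max\big(0,-\la\chi,\sigma\ra\big)\,.
\end{equation}
Combining \eqref{termwt}--\eqref{hid}, the contribution of the term $\nu$ to $\deg_\sigma$ is at most
\begin{equation}\label{term}
\deg_{N\nu+\sigma}F-Nk\,.
\end{equation}

If $\nu$ and $\sigma$ lie in a common cone, then \eqref{term} is at most $\deg_\sigma F$ by \eqref{subadd}. If they do not, it is at most
$$
\varphi(N\nu+\sigma)-\varphi(N\nu)<\varphi(\sigma)\,.
$$
This proves everything except the strictness at $\lambda$.

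So let $\sigma=\lambda$. Every cone lies in a closed Weyl chamber, so the only $\nu\in W\lambda$ that shares a cone with $\lambda$ is $\lambda$ itself. The corresponding term is \eqref{kernels}, which is $u$ plus terms of lower weight. It cancels the component $u$ of $\Res_\lambda F$.
\end{proof}

\subsubsection{}\label{s_order}

Given a bound $\varphi$ and a slope $s$, generic or not, consider the finite set
$$
S(\varphi,s)=\big\{(\lambda,k):\ \lambda\text{ a dominant ray},\ k\in\Z,\ \la s,\lambda\ra<k\le\varphi(\lambda)\big\}\,.
$$
We order it as follows. Take $\eta>0$ so small that no interval $\big(\varphi(\lambda),\varphi(\lambda)+\eta\|\lambda\|\big]$ contains an integer, and set
$$
\varphi_\tau=(1-\tau)\,s+\tau\,\big(\varphi+\eta\|\cdot\|\big)\,.
$$
For each pair in $S(\varphi,s)$ there is a unique $\tau\in(0,1)$ with $\varphi_\tau(\lambda)=k$. The pairs are listed by decreasing $\tau$, with ties broken arbitrarily.

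\begin{Proposition}\label{p2}
Let $\deg F\le\varphi$. Apply to $F$, for each pair in $S(\varphi,s)$ in turn, either $\ba_{\lambda,k}$ or $\bb_{\lambda,k}$. For any such choices, the result lies in $\cD[s]$.
\end{Proposition}

\begin{proof}
The bounds $\varphi_\tau$ are strictly convex for $\tau>0$, and $\deg F\le\varphi_1$. Let $\tau$ decrease from $1$. Degrees at rays are integers, so the inequality $\deg\le\varphi_\tau$ can be lost only when some $\varphi_\tau(\lambda)$ decreases through an integer $k$. Up to the action of $W$, these events are the pairs in $S(\varphi,s)$.

At such an event, Lemma \ref{l2} makes the inequality strict on the orbit of $\lambda$, and keeps it strict wherever it was strict. So the inequality persists past this value of $\tau$. The final class has degree at most $\varphi_\tau$ for all small $\tau>0$, and hence at most $s$.
\end{proof}

\subsection{Windows}

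\subsubsection{}

The next lemma uses only the self-duality of $U$ and the condition on the strata in (A3).

\begin{Lemma}\label{l3}
Suppose $F\in\cD$ vanishes on the semistable locus, and that
\begin{equation}\label{narrow}
\tp_\sigma F+\tp_{-\sigma}F<\tfrac12\sum_{\chi\in U}|\la\chi,\sigma\ra|
\end{equation}
for every $\sigma$ in \eqref{KN}. Then $F=0$.
\end{Lemma}

\begin{proof}
We add the strata one at a time. Let $M'$ be an open union of strata in which $S_\sigma$ is closed, and suppose $F$ vanishes on $M'\setminus S_\sigma$. Then $F|_{M'}$ is pushed forward from $Z\cap S_\sigma$.

Solve the equation $\mu=0$ on $M^\sigma_\circ\times M_{\sigma<0}$ weight by weight. In weight $-j$, it is an inhomogeneous linear equation for the component of weight $-j$, with linear part $d\mu$. By (A3), the projection
$$
Z\cap\big(M^\sigma_\circ\times M_{\sigma<0}\big)\to Z\cap M^\sigma_\circ
$$
is thus a tower of affine bundles, and these equations are transverse. By homotopy invariance, $F|_{M'}=\Ind_\sigma g$ for some class $g$ on $Z\cap M^\sigma_\circ$.

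Let $N$ be the normal bundle of $S_\sigma$. Its restriction to $M^\sigma_\circ$ has class $(M-\fg)_{\sigma>0}$. By the self-intersection formula,
$$
(\Res_\sigma F)\big|_{M^\sigma_\circ}=g\cdot\be(N\oplus E_{\sigma<0})\,.
$$
The components of highest and lowest weight in this Euler class are line bundles, up to sign. Their weights differ by the right side of \eqref{narrow}. So \eqref{narrow} forces $g=0$, and $F$ vanishes on $M'$.
\end{proof}

\subsubsection{}

\begin{Proposition}\label{p3}
For generic $s$, the restriction $\cD[s]\to K_\bT(X)$ is an isomorphism.
\end{Proposition}

\begin{proof}
Any class on $X$ extends to a class $F$ on $\fX$. Apply Proposition \ref{p2}, choosing $\ba_{\lambda,k}$ when $\la\theta,\lambda\ra>0$ and $\bb_{\lambda,k}$ otherwise. By \eqref{unst} this does not change $F|_X$, which proves surjectivity.

Now let $F\in\cD[s]$. Since $s$ is generic, $\deg_\sigma F<\la s,\sigma\ra$ at every ray, and by \eqref{subadd} at every $\sigma\ne0$. Adding the inequalities for $\sigma$ and $-\sigma$ gives \eqref{narrow}. So Lemma \ref{l3} proves injectivity.
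\end{proof}

We denote the inverse isomorphism by $\Stab_s$.

\subsection{The correspondence and its kernel}\label{s_main}

\subsubsection{}

Let $\cR$ be the ring obtained from $K_\bT(\pt)[q^{\pm1},z^{\pm1}]$ by inverting $1-y_{\lambda,k}$ for all rays $\lambda$ and all integers $k$. Tensor products are taken over $K_\bT(\pt)$. Since $\la\theta,\lambda\ra\ne0$, expansion in $z$ embeds $K_\bT(X)\otimes\cR$ in $K_\bT(X)[q^{\pm1}][[z]]$. Fix $0<\varepsilon\ll1$, so that the slope $\varepsilon\theta$ is generic.

\begin{Theorem}\label{t1}
Let $X$ be a Nakajima variety, or any quotient satisfying \textup{(A1)--(A3)}.
\begin{itemize}
\item[\textup{(i)}] For every descendent $F$, and every bound $\varphi$ with $\deg F\le\varphi$, the equivalent relative insertion is
\begin{equation}\label{formula}
\Rel(F)=\Bigg(\prod^{\longleftarrow}_{(\lambda,k)\in S(\varphi,\varepsilon\theta)}\bB_{\lambda,k}\ F\Bigg)\Bigg|_X\,,
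\end{equation}
where the operators act in the order of Section \ref{s_order}. In particular,
$$
\Rel(F)\prod_{(\lambda,k)\in S(\varphi,\varepsilon\theta)}\big(1-c_\lambda z^\lambda q^k\big)\ \in\ K_\bT(X)[q^{\pm1},z^{\pm1}]\,.
$$
\item[\textup{(ii)}] The classes \eqref{partial} generate all relations between descendents. That is, the sequence
\begin{equation}\label{exact}
\bigoplus_{\textup{rays }\lambda}\cD^\lambda\otimes\cR\ \xrightarrow{\ \partial\ }\ \cD\otimes\cR\ \xrightarrow{\ \Rel\ }\ K_\bT(X)\otimes\cR\ \to\ 0
\end{equation}
is exact.
\item[\textup{(iii)}] For every generic slope $s$, the map $\Rel$ takes $\cD[s]\otimes\cR$ isomorphically onto $K_\bT(X)\otimes\cR$.
\end{itemize}
\end{Theorem}

The first arrow in \eqref{exact} does not involve $\theta$. So the relations between descendents are the same for all stability conditions that satisfy our assumptions.

\subsubsection{}

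Write $\bB_{\varphi,s}$ for the ordered product of the operators \eqref{B} over $S(\varphi,s)$. Expand its numerator into words in $\ba$ and $\bb$. Proposition \ref{p2} and formula \eqref{Bpartial} then show that, for $\deg F\le\varphi$,
\begin{equation}\label{reduce}
\bB_{\varphi,s}F\in\cD[s]\otimes\cR\,,\qquad F-\bB_{\varphi,s}F\in\operatorname{image}\partial\,.
\end{equation}
This reduces the theorem to the following statement. For Nakajima varieties it is Theorem 1 of \cite{AO}.

\begin{Proposition}\label{p4}
We have $\Rel\circ\Stab_{\varepsilon\theta}=1$.
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{t1}]
By Proposition \ref{p1}, $\Rel\circ\,\partial=0$. By \eqref{reduce}, every class is congruent to a class in $\cD[\varepsilon\theta]\otimes\cR$ modulo the image of $\partial$. On that submodule, $\Rel$ is the restriction to $X$ by Proposition \ref{p4}, and it is bijective by Proposition \ref{p3}. This proves (i) and (ii).

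In (iii), surjectivity follows from (ii) and from \eqref{reduce} for the slope $s$. The map is injective because the series $\Rel\circ\Stab_s$ has constant term $1$.
\end{proof}

\subsubsection{}

The proof of Proposition \ref{p4} starts from a $q$-difference equation. Put $s=\varepsilon\theta$, let $\cL$ be the line bundle of the character $\theta$, and set
$$
\Psi(z)=\bV\circ\Stab_s=\sum_d\Psi_d\,z^d\,,\qquad
\bM(z)\,\alpha=\big(\bB_{s+\theta,s}\Stab_{s+\theta}\alpha\big)\big|_X\,.
$$
By \eqref{reduce} and Proposition \ref{p1}, we have $\bV\circ\Stab_{s+\theta}=\Psi\,\bM$.

On the other hand, multiplication by $\cL$ adds $\theta$ to the degree, so $\Stab_{s+\theta}=\cL\Stab_s\cL^{-1}$. On quasimaps of degree $d$ from $\bP^1$ we have $\ev_0^*\cL=q^{\la\theta,d\ra}\ev_\infty^*\cL$. Therefore
\begin{equation}\label{qde}
\cL\,\Psi(q^\theta z)\,\cL^{-1}=\Psi(z)\,\bM(z)\,.
\end{equation}

The set $S(s+\theta,s)$ consists of the pairs with $1\le k\le\la\theta,\lambda\ra$. So $\bM$ is a power series in the corresponding monomials $y_{\lambda,k}$. Its constant term comes from the product of the operators $\ba_{\lambda,k}$, and equals $1$ by \eqref{unst}. Thus
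\begin{equation}\label{Mshape}
\bM(z)=1+\sum_{\la\theta,e\ra>0}\bM_e\,z^e\,,
\end{equation}
where $\bM_e$ involves only the powers $q^j$ with $1\le j\le\la\theta,e\ra$.

\subsubsection{}

\begin{proof}[Proof of Proposition \ref{p4}]
We claim that, for $d\ne0$,
\begin{equation}\label{limits}
\Psi_d=O(q)\quad\text{as }q\to0\,,\qquad\Psi_d=O(1)\quad\text{as }q\to\infty\,.
\end{equation}
We argue by induction on $\la\theta,d\ra$. The coefficient of $z^d$ in \eqref{qde} reads
\begin{equation}\label{recursion}
q^{\la\theta,d\ra}\,\cL\,\Psi_d\,\cL^{-1}-\Psi_d=\sum_{e\ne0}\Psi_{d-e}\,\bM_e\,.
\end{equation}
By \eqref{Mshape} and the induction hypothesis, the right side is $O(q)$ at zero and $O(q^{\la\theta,d\ra})$ at infinity.

Some power $\cL^n$ is generated on $X$ by finitely many $\bT$-semiinvariant sections, and their Koszul complex gives a relation $\prod_j(1-t_j\cL^{-n})=0$. So every class on $X$ lies in a finitely generated $K_\bT(\pt)$-submodule that is stable under $\cL^{\pm1}$. On such a submodule, $\Psi_d$ and $\cL\Psi_d\cL^{-1}$ either both vanish, or have the same finite order at $q=0$ and the same finite order at $q=\infty$. Hence on the left of \eqref{recursion}, the second term dominates at zero and the first dominates at infinity. This proves \eqref{limits}.

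By (Q3), the coefficients of $\bJ$ also satisfy \eqref{limits}. Hence so do the coefficients of
$$
\Rel\circ\Stab_s=\bJ^{-1}\,\Psi\,.
$$
By (Q2), their values on any class are Laurent polynomials in $q$. A Laurent polynomial that vanishes at zero and is bounded at infinity is zero. So only the constant term remains.
\end{proof}

\section{Refinements and examples}

In this section, $X=\cM(\bv,\bw)$ is a Nakajima variety.

\subsection{Poles and roots}

\subsubsection{}

Let $x_a$ be the coordinates on $H$, for all vertices together. The rays are $\pm\lambda_A$, where $A$ is a nonempty set of indices and $\lambda_A$ scales the coordinates $x_a$ with $a\in A$, see the Appendix. Up to $W$, the set $A$ is determined by its dimension vector $\beta=\dim A$.

For $\lambda=\pm\lambda_A$, the rank $r_\lambda$ is the number $r_\beta$ in \eqref{poles}. From $\cT=P+\hbar^{-1}P^\vee$ we find
$$
\det\cT_{\lambda<0}=\kappa_\lambda^{-1}\hbar^{-\ell_\lambda}\,,\qquad c_\lambda=(-1)^{r_\lambda}\hbar^{\ell_\lambda}\,.
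$$
With the substitution \eqref{zz}, the elements $1-y_{\lambda,k}$ become \eqref{poles}.

Call $\beta$ \emph{essential} if it is proportional to a root of the quiver and $\cM(\bv-\beta,\bw)\ne\varnothing$.

\begin{Theorem}\label{t2}
For every $F\in\cD$, the class $\Rel(F)$ has a denominator which is a product of factors $1-y_{\lambda,k}$ over distinct pairs $(\lambda,k)$, where $\lambda=\pm\lambda_A$ is dominant, $k>\la\varepsilon\theta,\lambda\ra$, and $\dim A$ is essential.
\end{Theorem}

The proof treats one wall at a time.

\subsubsection{}

Fix a wall and a point $s'$ on it that lies on no other wall. Let $s''$ be a generic slope very close to $s'$, on the same side of the wall as $\varepsilon\theta$. By \eqref{reduce},
\begin{equation}\label{three}
\Rel(F)=\big(\bB_{s'',\varepsilon\theta}\,\bB_{s',s''}\,\bB_{\varphi,s'}\,F\big)\big|_X\,.
\end{equation}
The pairs $(\lambda,k)$ that define our wall occur only in the middle product, and it contains no others.

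\begin{Lemma}\label{l4}
In the middle product of \eqref{three}, the factors with inessential $\dim A$ act as the identity.
\end{Lemma}

\begin{proof}
The rays in this product all have the same sign and proportional dimension vectors. We take the sign to be positive, the other case being symmetric. The ratio
$$
\|\lambda_A\|\big/|A|=2\big(|\bv|-|A|+1\big)
$$
decreases with $|A|$, so in the order of Section \ref{s_order} the larger sets come first.

Let $F'$ be one of the classes to which the pair $(\lambda,k)$ is applied, where $\lambda=\lambda_A$ and $\beta=\dim A$. The proof of Proposition \ref{p2} and the integrality of degrees give $\deg F'\le s'$. This inequality is strict at $\lambda_B$ if $\dim B$ is not proportional to $\beta$, by the choice of $s'$. It is also strict if $\dim B$ is proportional to $\beta$ and larger, since then either $\la s',\lambda_B\ra\notin\Z$ or $\lambda_B$ has already been treated.

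Suppose $\beta$ is inessential. We must show that the component $u$ of $\Res_\lambda F'$ used in Definition \ref{d2} is zero. It is a class on
$$
\fX^\lambda=\fX(\beta,0)\times\fX(\bv-\beta,\bw)\,.
$$
Give this stack the stability condition $(\zeta,\theta)$, where $\zeta$ is generic subject to $\zeta\cdot\beta=0$. The stable factors of a $\zeta$-semistable representation of dimension $\beta$ have dimension vectors proportional to $\beta$. The dimension vector of a stable representation of a preprojective algebra is a root \cite{CB,BS}. Since $\beta$ is inessential, $\fX^\lambda$ has no semistable points.

The stack $\fX^\lambda$ is again cut out by a moment map, so Lemma \ref{l3} applies to it, see the Appendix. It remains to check \eqref{narrow} for $u$ and for every $\sigma$ that pairs nontrivially with $(\zeta,\theta)$. Adding \eqref{topu} for $\sigma$ and $-\sigma$ gives
$$
\tp_\sigma u+\tp_{-\sigma}u\le\tfrac12\sum_{\chi\in U^\lambda}|\la\chi,\sigma\ra|+\sum_\pm\Big(\deg_{N\lambda\pm\sigma}F'-\la s',N\lambda\pm\sigma\ra\Big)\,.
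$$
Both terms of the last sum are nonpositive. By \eqref{subadd}, one of them is negative as soon as the smallest cone containing $N\lambda+\sigma$ or $N\lambda-\sigma$ has a ray at which $\deg F'<s'$.

If $\sigma$ has a nonzero coordinate outside $A$, then one of these two cones has a ray $\lambda_B$ with $B\supsetneq A$. Otherwise $\sigma$ is supported on $A$ and $\la\zeta,\sigma\ra\ne0$. Then the cone of $N\lambda+\sigma$ has a ray $\lambda_B$ with $\zeta\cdot\dim B\ne0$. In both cases the inequality is strict at $\lambda_B$.
\end{proof}

\subsubsection{}

\begin{proof}[Proof of Theorem \ref{t2}]
Group the factors of the denominator in Theorem \ref{t1} by walls, and write it as $\prod_wD_w$. For each of these walls, let $D'_w$ be the product of the essential factors in the middle term of \eqref{three}. We have
$$
\Rel(F)\prod_wD'_w=\frac{Q}{\prod_wD_w}\,,\qquad Q\in K_\bT(X)[q^{\pm1},z^{\pm1}]\,.
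$$
By Lemma \ref{l4}, for each $w$ the left side also has a denominator that involves only walls other than $w$.

Monomials $y$ and $y'$ from different walls have linearly independent exponents in $(z,q)$. So $K_\bT(X)[q^{\pm1},z^{\pm1}]$ is a direct sum of copies of $K_\bT(X)[y^{\pm1},y'^{\pm1}]$, and $1-y,\,1-y'$ is a regular sequence on it. It follows that each $D_w$ divides $Q$, and then that their product does.
\end{proof}

\subsection{Example: the Hilbert scheme of points}\label{s_Hilb}

For $X=\Hilb(\C^2,n)$ and $\theta=1$, we have $r_m=m$ for $1\le m\le n$. The denominator that Theorem \ref{t1} gives for the operator $\bM=\Rel\circ\Stab_{1+\varepsilon}$ is
\begin{equation}\label{Hilbden}
\prod_{m=1}^n\prod_{k=1}^m\Big(1-(-\hbar^{1/2}\bz)^mq^k\Big)\,.
\end{equation}
For a reduced fraction $a/b\in(0,1]$, put $y=(-\hbar^{1/2}\bz)^bq^a$. The factors with $k/m=a/b$ are $1-y^l$ with $l\le n/b$. So \eqref{Hilbden} vanishes to order $\lfloor n/bj\rfloor$ where $y$ is a primitive $j$th root of unity.

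These orders are attained, as one reads off from the formula of Okounkov and Smirnov \cite{OS} for the operator in \eqref{qde}, also reproduced in \cite{D}. Up to conventions, it is an ordered product over the fractions $a/b$. The factor for $a/b$ rescales the creation operators of a Heisenberg algebra. The $j$th of them has degree $bj$, and is multiplied by a function with simple poles at $y^j=1$ and no zeros at roots of unity. The factors for other fractions are invertible at a generic point of these divisors. A state that contains $\lfloor n/bj\rfloor$ copies of this creation operator therefore gives a pole of the full order. Thus \eqref{Hilbden} is the least common denominator.

\subsection{Bethe eigenfunctions}

\subsubsection{}

Set $q=1$. Give the equivariant variables a numerical value $t\in\bT$ with $\hbar\ne1$, and give $z$ a numerical value at which none of the factors \eqref{poles} vanishes. This defines a homomorphism $\cR\to\C$, along which \eqref{exact} may be specialized.

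Write $\fb_\alpha=\fb(\Stab_{\varepsilon\theta}\alpha)$. A symmetric Laurent polynomial $\bp$ acts on $K_\bT(X)\otimes_t\C$ by the quantum multiplication
$$
\bp\star\alpha=\Rel\big(\bp\cdot\Stab_{\varepsilon\theta}\alpha\big)\,.
$$

Call $x\in H$ \emph{admissible} if $\chi(x,t)\ne1$ for every weight $\chi$ of $M\oplus E\oplus\fg$ that involves two different coordinates. Let $\Be$ be the scheme of admissible solutions, modulo $W$, of the equations
\begin{equation}\label{Bethe}
\be(\cT_{\lambda>0})=z^\lambda\kappa_\lambda^{-1}\,\be(\cT_{\lambda<0})\,,\qquad\lambda=\lambda_{\{a\}}\,,
\end{equation}
one for each coordinate $x_a$. After the substitution \eqref{zz}, these are the Bethe equations from the Appendix to \cite{AO}.

\subsubsection{}

\begin{Proposition}\label{pBethe}
The scheme $\Be$ is finite. The map
$$
K_\bT(X)\otimes_t\C\to\C[\Be]\,,\qquad\alpha\mapsto\fb_\alpha\big|_\Be\,,
$$
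is onto, and takes $\bp\,\star$ to multiplication by $\bp$. In particular, the linear forms $\alpha\mapsto\fb_\alpha(x)$, for $x\in\Be$, are nonzero and linearly independent eigenvectors of the transposed operators.
\end{Proposition}

\begin{proof}
Multiply the equations \eqref{Bethe} over $a\in A$. The weights with both indices in $A$ contribute the same invertible factor to the two sides. So \eqref{Bethe} holds on $\Be$ for $\lambda_A$, and hence for every ray. By \eqref{shuffle}, the functions $\fb(\partial_\lambda g)$ vanish on $\Be$. Theorem \ref{t1} then gives
$$
\fb(F)\big|_\Be=\fb_{\Rel(F)}\big|_\Be\qquad\text{for all }F\in\cD\,.
$$
This proves the statement about $\bp\,\star$. Taking $F=\bp\cdot\cO_\fX$, it also shows that the span of the functions $\fb_\alpha|_\Be$ contains the image $\mathscr{A}$ of the ring of symmetric Laurent polynomials.

This span is finite-dimensional, because the numerators of the $\fb_\alpha$ have bounded degrees. So $\mathscr{A}$ is finite-dimensional. The ring $\C[\Be]$ contains $\mathscr{A}$ and is a localization of it, and therefore equals $\mathscr{A}$.
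\end{proof}

\subsection*{Appendix: the standing assumptions}

Here we check the assumptions of Section \ref{s_ass} for the targets named in the Introduction.

\smallskip\noindent
\textbf{Quivers.} Let $G=\prod GL(V_i)$, and let $M$ and $E$ be sums of spaces of maps between the $V_i$ and the framing spaces. Take $\Xi=\{x_a^{\pm1},\,x_a/x_b\}$. A cone of the fan is given by an ordering of the numbers $\sigma_a$ and $0$. The rays of the smallest cone containing $\sigma$ are $\lambda_B$ for the nonempty sets $B=\{a:\sigma_a\ge c\}$, and $-\lambda_B$ for the nonempty sets $B=\{a:\sigma_a\le-c\}$, where $c>0$.

So (A2) holds if $\theta\cdot\beta\ne0$ for all $0<\beta\le\bv$. Semistable framed representations are then stable and have no automorphisms. For a Nakajima variety, this can be arranged by moving $\theta$ within its chamber.

If $\cT$ is self-dual, a module $P$ as in \eqref{level} exists. Indeed, as a $G$-module $\cT$ is a combination of trivial modules, of pairs $V+V^\vee$, and of the modules $\End V_i$. For the last two we put $V$ and $\bv_iV_i-\det V_i$ into $P$, respectively. For a symmetric quiver without relations we have $E=0$, and there is nothing more to check.

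\smallskip\noindent
\textbf{Moment maps.} Let $\mu$ be the moment map of a symplectic representation. Then $\cT$ is self-dual, and the cokernel of $d\mu$ at a point $m$ is dual to the stabilizer $\fg_m$. It vanishes where the action is free. For $m\in M^\sigma_\circ$ we have $\fg_m\subset\fg_{\sigma\le0}$ by \eqref{KN}, so the cokernel has no negative weights. Thus the condition on the strata in (A3) holds for every character, generic or not.

This completes the check for Nakajima varieties. For a hypertoric variety with generic $\theta$, condition (A2) is the usual unimodularity criterion for the quotient to be smooth.

\smallskip\noindent
\textbf{Laumon spaces.} We use the chainsaw description \cite{FR}. For $i\in\Z/n$, the space $M$ consists of maps
$$
A_i:V_i\to V_i\,,\quad B_i:V_i\to V_{i+1}\,,\quad I_i:\C\to V_i\,,\quad J_i:V_i\to\C\,,
$$
and $\mu_i=A_{i+1}B_i-B_iA_i+I_{i+1}J_i$. The finite Laumon spaces are the case $V_0=0$. As a $G$-module, $\cT=\sum(V_i+V_i^\vee)$ is self-dual.

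Take $\theta=\prod\det V_i$ and the standard norm. Let $V''\subset V$ be the subspace generated by the image of $I$ under $A$ and $B$. Stability means $V''=V$. At a point of $M^\sigma_\circ$ we have $V=V'\oplus V''$, and $\sigma$ scales $V'$.

A linear form on the cokernel of $d\mu$ is a collection of maps $\xi_i:V_{i+1}\to V_i$ that commute with $A$ and $B$ and kill the image of $I$. Such a collection vanishes on $V''$. At a stable point it is therefore zero. At a point of $M^\sigma_\circ$ it has no component in $\Hom(V'',V')$, which is where the dual of $E_{\sigma<0}$ lies. This gives (A3).

\end{document}
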